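\documentclass[twoside]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[boxruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}
\usepackage[nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TL}{\widetilde{O}}
\newcommand{\est}{\mathit{est}}
\newcommand{\piv}{\mathit{pivot}}
\newcommand{\ball}{\mathit{ball}}
\newcommand{\ctr}{\mathit{ctr}}
\newcommand{\out}{\mathit{out}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\js}{j^{*}}
\newcommand{\desc}{\textsc{Descend}}
\newcommand{\hub}{\textsc{UseHubs}}

\title{1.446-Approximate Shortest Paths in Almost Quadratic Time\\ for vertex pairs a constant distance apart}
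\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gupta (FOCS 2025) showed that in an undirected, unweighted graph, $\TL(n^{2+1/k})$ time\footnote{$\TL(\cdot)$ suppresses polylogarithmic factors.} suffices to 2-approximate every distance larger than $O(\log k)$. Later work removed the dependence on $k$ from this threshold, but kept the stretch at 2. We reduce the stretch to $1.446$. For every fixed $k$, our algorithm runs in $O(n^{2+1/k})$ time and returns a $1.446$-approximation of every distance larger than an absolute constant, which does not depend on $k$. The algorithm is randomized and is correct with high probability. It uses the recent optimal bounds for rectangular matrix multiplication, together with a spectral decomposition that splits the vertices near a path into small blocks and a low-rank part.
\end{abstract}

\section{Introduction}

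Let $G=(V,E)$ be an undirected, unweighted graph on $n$ vertices, and write $|st|$ for the distance between $s$ and $t$. An algorithm for $(\alpha,\beta)$-approximate all-pairs shortest paths (APSP) outputs numbers $\est(s,t)$ with
\[
|st|\le \est(s,t)\le \alpha|st|+\beta \qquad\text{for all } s,t\in V .
\]
We call $\alpha$ the \emph{stretch}. The output has $n^2$ entries, and we ask how accurate it can be when the running time is close to $n^2$.

Dor, Halperin and Zwick \cite{DHZ00}, extending the work of Aingworth, Chekuri, Indyk and Motwani \cite{ACIM99}, obtained additive error $2k$ in $\TL(n^{2+1/(3k-1)})$ time for $k\ge2$. This gives stretch 2 for pairs at distance at least $2k$. Roditty \cite{Rod23} and Saha and Ye \cite{SY24} improved the constants in this trade-off. Gupta \cite{Gup25} then improved it exponentially: in $\TL(n^{2+1/k})$ time, his combinatorial algorithm has stretch 2 for all pairs at distance at least $O(\log k)$.

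Fast matrix multiplication (FMM) removes the dependence on $k$. Gupta and Shandilya \cite{GS26} reached stretch 2 in $\TL(n^2)$ time for all pairs at distance at least 906. Moreover, as Saggi and Sapir \cite{SS26} point out, the rectangular FMM bounds of 2026 \cite{Uzn26,ABZ26} make the 2-approximation algorithms of \cite{DFK24,SY24} run in $n^{2+o(1)}$ time for all pairs. \Cref{tab:results} lists these results.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c|c}
\toprule
Stretch & Running time & Pairs at distance at least & Uses FMM & Reference\\
\midrule
2 & $\TL(n^{2+O(1/k)})$ & $k$ & no & \cite{DHZ00,Rod23,SY24}\\
2 & $\TL(n^{2.25})$ & 1 & no & \cite{Rod23}\\
2 & $\TL(n^{2+1/k})$ & $O(\log k)$ & no & \cite{Gup25}\\
2 & $\TL(n^{2})$ & 906 & yes & \cite{GS26}\\
2 & $n^{2+o(1)}$ & 1 & yes & \cite{DFK24,SY24,SS26}\\
\midrule
$\mathbf{1.446}$ & $O(n^{2+1/k})$ & $O(1)$, independent of $k$ & yes & \Cref{thm:main}\\
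\bottomrule
\end{tabular}
\caption{Approximate APSP in undirected, unweighted graphs.}
\label{tab:results}
\end{table}

If every pair has to be approximated, then any stretch below 2 is as hard as Boolean matrix multiplication \cite{DHZ00}. That reduction, however, only concerns pairs at distance 2. This leaves the following question.

\begin{quote}\itshape
How small can the stretch be in almost quadratic time, if pairs closer than a fixed constant are exempt?
\end{quote}

Pivots near the endpoints, combined with one optimal rectangular product, lead naturally to the value $3/2$ and stop there (see \Cref{sec:overview}). We go below it.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every fixed $k\ge1$, a randomized algorithm runs in $O(n^{2+1/k})$ time and, with high probability, returns estimates with $\est(s,t)\ge|st|$ for all pairs and
\[
\est(s,t)\le 1.446\,|st| \qquad\text{whenever } |st|\ge c .
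\]
\end{theorem}

Compared with the theorem of \cite{Gup25}, the stretch drops from 2 to $1.446$ and the threshold drops from $O(\log k)$ to a constant. Our estimates also satisfy $\est(s,t)\le2|st|+1$, so the algorithm is $(1.446,O(1))$-approximate for all pairs. Since $k$ is arbitrary, its exponent is $2+o(1)$ in the sense customary for FMM-based algorithms.

The theorem has limitations. The algorithm is not combinatorial, its overhead over $n^2$ is not polylogarithmic, and $c$ is very large. The natural goal is stretch $1+\varepsilon$ with a threshold that depends only on $\varepsilon$, and we do not reach it.

\subsection{Other related results}

\begin{enumerate}
\item Additive and near-additive approximation.

Elkin \cite{Elk05} computes $(1+\varepsilon,\beta)$-approximate distances in $O(n^{2+1/k})$ time, and Jin, Kirkpatrick, Stawarz and Vassilevska Williams \cite{JKSV26} speed up additive approximation by applying FMM to clusters. In these results the additive term grows with $k$. So it does not stay bounded as the exponent tends to 2.

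\item Techniques that we borrow.

\Cref{sec:descend} adapts Gupta's doubly exponential sampling and his procedures \textsc{UpdateFrom} and \textsc{Triangulate} \cite{Gup25}. It crosses long subpaths by jumping between pivots, as near-additive emulators do \cite{EP04,TZ06}. Gupta and Shandilya \cite{GS26} introduced the case distinction that ends our proof: a large ball on the path is handled by FMM, and small balls by enumeration. \Cref{sec:split} is a version of the theorem of Arora, Barak and Steurer \cite{ABS15} that a graph either has few large eigenvalues or has a small non-expanding set. We implement it with the truncated walks of Spielman and Teng \cite{ST13} and with the sampling estimator for matrix products \cite{DKM06}. Our main contribution is the use of this dichotomy for distances, in \Cref{sec:search,sec:hub}.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

Let $B(v,r)$ be the set of vertices at distance at most $r$ from $v$. We write $[u,v]$ for a weighted edge of an auxiliary graph. We work on a word RAM with $O(\log n)$-bit words. High probability means probability at least $1-1/n$. We fix $k\ge2$, assume that $n$ is large in terms of $k$, and omit the rounding of powers of $n$. Constants hidden in running times and in cardinalities may depend on $k$. \emph{Constants hidden in bounds on distances are absolute.} We use
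\[
\gamma=10^{-5},\qquad \theta=2^{-20}<\gamma/9,\qquad C=27/\gamma .
\]

The table $\est$ is symmetric, has zero diagonal, and only decreases. We never write a value smaller than the true distance. We initialize the table with the $(2,1)$-approximation of \cite{BK07}, which takes $\TL(n^2)$ time, and with the $+2k$-approximation of \cite{DHZ00}. The latter has stretch at most $1.4$ when $|st|\ge5k$. So it is enough to run a separate algorithm for each distance $d$ with $d_0\le d\le5k$, where $d_0$ is a sufficiently large absolute constant. \emph{From now on $d$ is fixed.}

We use the following bound of Uzna\'nski, which extends the method of \cite{Ope26}; see also \cite{ABZ26}. Here $\omega(a,b,c)$ is the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. It is symmetric in its arguments.

\begin{theorem}[{\cite[Theorem 1.1]{Uzn26}}]\label{thm:fmm}
Over every field of characteristic zero, $\omega(a,b,c)=a+b$ whenever $a\ge b\ge c>0$ and $c\le ab/(a+b)$.
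\end{theorem}

Let $b_0=1$ and $b_{i+1}=b_i^2/(1+b_i)$, and put $R_i=n^{b_i-b_{i+1}}=n^{b_i/(1+b_i)}$. Thus
\[
(b_1,b_2,b_3,b_4)=\left(\tfrac12,\tfrac16,\tfrac1{42},\tfrac1{1806}\right),\qquad
(R_0,R_1,R_2,R_3)=(n^{1/2},n^{1/3},n^{1/7},n^{1/43}).
\]
Splitting the rows into groups of size $n^{b_i}$ and applying \Cref{thm:fmm} gives the following.

\begin{lemma}\label{lem:fmm}
For $0\le i\le3$, an $N\times R_i$ matrix and an $R_i\times n$ matrix with $O(\log n)$-bit fixed-point entries can be multiplied exactly in $(N+n^{b_i})\,n^{1+o(1)}$ time.
\end{lemma}

In running times, $n^{o(1)}$ stands for $O(n^{\varepsilon})$ with a fixed $\varepsilon>0$ of our choice; $\varepsilon=1/(2k)$ will do. The product is computed by applying one rational bilinear identity recursively to depth $O(\log n)$, so all intermediate numbers have $O(\log n)$ bits.

\begin{definition}[Nested samples]
Let $J=\lceil\log_2k\rceil+21$, $\js=J-19$ and $D_j=n^{2^{j-J-1}}$. Then $D_{j+1}=D_j^2$, $D_J=\sqrt n$, $D_{\js}=n^\theta$ and $D_1\le n^{1/(2k)}$. Choose $V=A_0\supseteq A_1\supseteq\dots\supseteq A_J$ so that, for $j\ge1$, the set $A_j$ contains the vertices independently with probability $\Theta(\log n)/D_j$. Then add to every $A_j$ with $j\le\js$ a set of $\TL(n^{0.999})$ \emph{hubs}, to be specified in \Cref{sec:main}.
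\end{definition}

\begin{definition}[Pivots and balls]
The vertex $\piv_j(v)$ is a nearest vertex of $A_j$ to $v$, and $\ball_j(v)$ is the set of vertices strictly closer to $v$ than $\piv_j(v)$. If $v$ cannot reach $A_j$, the pivot is absent and its distance is infinite.
\end{definition}

\subsection{New notations}

\begin{definition}[Level]
Let $\rho=\lceil\sqrt d\,\rceil$. The \emph{level} of $v$ is the largest $j$ with $|v\,\piv_j(v)|\le\rho$.
\end{definition}

\begin{definition}[The graphs $G_j$]
Every $G_j$ contains the edges $[v,\piv_i(v)]$ for all $v$ and $i$. For $j<J$, it also contains all edges of $G$ incident to a vertex $v$ with $|v\,\piv_j(v)|>1$, and the edges $[u,y]$ for $u\in A_j$ and $y\in\ball_{j+1}(u)$. The graph $G_J$ contains a $+2$-spanner of $G$ with $O(n^{3/2})$ edges, which can be found in $O(n^2)$ time \cite{Knu17}. The weight of each edge is the distance in $G$ between its ends.
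\end{definition}

The next lemma is routine, and its proof is in \Cref{app:sample}. We assume throughout that its conclusions hold.

\begin{lemma}\label{lem:sample}
With high probability, for every $j\ge1$ we have $|A_j|=\TL(n/D_j)$, and every set $B(v,r)$ with at least $D_j$ vertices meets $A_j$. In particular, a vertex of level at most $j<J$ has fewer than $D_{j+1}$ vertices in its closed neighborhood. The graph $G_0$ has $O(nD_1)$ edges, and $G_j$ has $\TL(nD_j)$ edges for $j\ge1$. All pivots and all graphs $G_j$ can be computed in $\TL(n^2)$ time.
\end{lemma}

\section{Overview}\label{sec:overview}

This section is informal and ignores errors of order $o(d)$. Let $z_0=s,z_1,\dots,z_d=t$ be a shortest path. There are three familiar ways to estimate its length.

\begin{enumerate}[noitemsep]
\item If $B(s,r)$ has $n^{\Omega(1)}$ vertices, it contains a pivot whose distances we can afford to compute. Going through this pivot costs an error of $2r$.
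\item If some $B(z_x,r)$ has $\sqrt n$ vertices, it meets a sample of size $\TL(\sqrt n)$. One $n\times\sqrt n\times n$ product then gives an error of $2r$.
\item If the balls along the path are small enough, we enumerate all such paths.
\end{enumerate}
Take $r=d/4$. If the first method fails at both endpoints, and the second fails at $z_{d/4}$ and $z_{d/2}$, then there are roughly $n\cdot\sqrt n\cdot\sqrt n$ paths to enumerate. So the three methods balance at stretch $3/2$. To do better, we must exploit balls whose size is polynomial but well below $\sqrt n$.

\subsection{Small blocks or low rank}

Suppose that $z_\tau$ is within distance $r$ of a set $H$ of slightly fewer than $n^{5/6}$ hubs, and that we know the distances from $H$. Each source $s$ has a short list of hubs that its paths may use. We would like to take, for every $t$, the best hub on this list. But scanning the lists is too slow, and $H$ is too large for FMM.

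Consider the midpoint $u=z_{\tau/2}$ and its own list $L(u)$. All hubs on this list are within $\lambda=\tau/2+r$ of $u$. So \emph{any} of them is a substitute for the right one, at an error of $2\lambda$. We may even replace ``the best hub of $L(u)$ is close to $t$'' by the linear statistic ``the fraction of $L(u)$ that is close to $t$''. Now look at the bipartite graph between midpoints and the hubs on their lists. There are two extreme cases.

\begin{itemize}
\item \emph{Small sets expand.} Then the operator that averages over lists has at most $\sqrt n$ significant singular values. Hence the matrix of fractions is close to a matrix of rank $\sqrt n$, apart from a few entries. FMM adds up the low-rank part over all midpoints reachable from $s$, and we correct the exceptional entries one by one. The error is $2\lambda=\tau+2r$.
\item \emph{The graph splits into about $\sqrt n$ blocks.} Then each block has fewer than $n^{1/3}$ hubs, and the list of $u$ lies in few blocks. A $\sqrt n\times n^{1/3}\times n$ product for each block finds the best hub for every midpoint. We pay $2r$ for the hub, and $\tau$ for a pivot of $s$ at distance $\tau/2$. The error is again $\tau+2r$.
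\end{itemize}

So the distance $\tau$ is paid once, while a hub used as a pivot of $s$ would make us pay it twice. If $H$ is larger, we repeat the dichotomy inside each block. With $g$ stages we can handle almost $n^{1-b_g}$ hubs at an error of $2r+2\tau(g-1)/g$.

\subsection{Paying for the overlap}

In the second case a list is covered by several blocks, and their number is polynomial in the number of midpoints per source. We can afford this only if we merge many nearby midpoints into one \emph{cell}. This is possible at a position where the level of the path jumps. If there is no jump near the intended position, then the levels grow slowly there, and Gupta's level-by-level method crosses that part of the path at negligible cost. Thus we choose all intermediate positions at jumps.

\section{Organisation of the paper}

\Cref{sec:descend} describes the level-by-level procedure \desc. \Cref{sec:split} proves the dichotomy between small blocks and low rank, and \Cref{sec:search} uses it to search nested lists of hubs. Neither of these two sections refers to distances. \Cref{sec:hub} applies the search to shortest paths, and \Cref{sec:main} proves \Cref{thm:main}.

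\section{Descending through the levels}\label{sec:descend}

In this section, all paths are shortest paths of length at most $3d$.

\begin{lemma}\label{lem:light}
Suppose that all vertices of a path from $y$ to $y'$, except possibly $y'$, have level at most $j$. Then the distance between $y$ and $y'$ in $G_j$ is at most $|yy'|+O(\sqrt d)$.
\end{lemma}

\begin{proof}
For $j=J$, use the spanner. Otherwise, walk along the path, and let $v\ne y'$ be the current vertex. If $|v\,\piv_j(v)|>1$, the next edge of the path is in $G_j$. If not, let $u=\piv_j(v)$. Since $v$ is farther than $\rho$ from $A_{j+1}$, we have $B(u,\rho-1)\subseteq\ball_{j+1}(u)$. So two edges of $G_j$ take us through $u$ to the vertex $\rho-2$ steps ahead, or to $y'$ if it is closer. Such a move wastes at most 2, and there are at most $1+3d/(\rho-2)$ of them.
\end{proof}

\begin{algorithm}[H]
\caption{\desc}
\For{$j=J$ \KwTo $0$, in decreasing order}{
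  \For{two passes}{
    \ForEach{$u\in A_j$}{
      Add to $G_j$, temporarily, an edge $[u,y]$ of weight $\est(u,y)$ for every $y\in V$\;
      Run Dijkstra's algorithm from $u$ and update $\est(u,\cdot)$\;
    }
  }
}
\ForEach{$s,t\in V$ and $0\le j\le J$}{
  $\est(s,t)\gets\min\{\est(s,t),\ |s\,\piv_j(s)|+\est(\piv_j(s),t)\}$\;
}
\end{algorithm}

By \Cref{lem:sample}, \desc\ takes $\TL(n^2D_1)=\TL(n^{2+1/(2k)})$ time. It extends a good estimate for a middle part of a path to the whole path.

\begin{definition}[Bridge]
Let $z_0=s,z_1,\dots,t$ be a path. A \emph{$j$-bridge of excess $\Delta$} consists of positions $x\le x'$ and vertices $u,v\in A_j$ such that:
\begin{enumerate}[noitemsep]
\item $u$ is one of the pivots of $z_x$, and $v$ is one of the pivots of $z_{x'}$;
\item all vertices before $z_x$ and all vertices after $z_{x'}$ have level at most $j$;
\item $|z_xu|+\est(u,v)+|vz_{x'}|\le x'-x+\Delta$.
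\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:descend}
Suppose that an $s$--$t$ path has a $j$-bridge of excess $\Delta$ when \desc\ is called. Afterwards, for every $0\le i\le j$,
\[
\est(s,t)\le|st|+\Delta+2|s\,\piv_i(s)|+O\big((j-i+1)\sqrt d\big).
\]
\end{lemma}

\begin{proof}
Consider iteration $j$, and let $p=\piv_j(s)$. In the first pass, the search from $v$ can go to $u$, then to $z_x$, then back along the path to $s$, and then to $p$. In the second pass, the search from $p$ can go to $v$, then to $z_{x'}$, and then along the path to $t$. By \Cref{lem:light},
\[
\est(p,t)\le|sp|+|st|+\Delta+O(\sqrt d).
\]
The final loop turns this into the claim for $i=j$.

For $j\ge1$, the same iteration creates a $(j-1)$-bridge. Let $a$ be the first vertex before $z_x$ that has level $j$, and let $u'=\piv_j(a)$. If there is none, let $a=z_x$ and $u'=u$. Define $b$ and $v'$ symmetrically on the other side. In the first pass, the search from $v$ reaches $u'$ through $u$, $z_x$ and $a$. In the second pass, the search from $u'$ reaches $v'$ through $v$, $z_{x'}$ and $b$. Each new pivot is within $\rho$ of the path. So $a,b,u',v'$ form a $(j-1)$-bridge of excess $\Delta+4\rho+O(\sqrt d)$. The lemma follows by induction on $j-i$.
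\end{proof}

\begin{lemma}\label{lem:top}
After one call to \desc, we have $\est(u,t)\le|ut|+O(\sqrt d)$ for all $u\in A_{\js}$ and $t\in V$ with $|ut|\le3d$.
\end{lemma}

\begin{proof}
Let $j$ be the largest level on a $u$--$t$ path. Then $\js\le j\le\js+19$. A vertex of level $j$ on the path, with its $j$-th pivot used for both ends, is a $j$-bridge of excess $2\rho$. Apply \Cref{lem:descend} with $i=\js$.
\end{proof}

\section{Small blocks or low rank}\label{sec:split}

The next lemma covers part of each list by a few small sets. Averages over the uncovered parts can then be interpolated from $R$ sampled rows.

\begin{lemma}\label{lem:split}
Let $U$ and $B$ be finite sets with $|U|\le n$, and let each $u\in U$ have a nonempty list $N(u)\subseteq B$ of size at most $\Gamma\le n$. Let $R$ and $m$ be integers with $n^{2\gamma}\le R\le n$, $m\ge n^{\Omega(1)}$ and $4m^{2/\gamma}\le n^\gamma$. In time $\TL\big(|U|\,\Gamma n^{3\gamma}(|U|/R+R)\big)$ we can compute subsets of $B$ called \emph{pieces}, sublists $N'(u)\subseteq N(u)$, a random sequence $I$ of at most $R$ elements of $U$, and a $U\times I$ matrix $\Phi$ with $O(\log n)$-bit fixed-point entries, such that:
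\begin{enumerate}[label=(\alph*),noitemsep]
\item Each piece has at most $|B|n^{3\gamma}/R$ elements. Each element of $B$ lies in at most $4m^{2/\gamma}$ pieces.
\item Each $u$ is given at most $4m^{2/\gamma}$ pieces, and they cover $N(u)\setminus N'(u)$.
\item Let $P(u,h)=2^{-\lceil\log_2|N(u)|\rceil}$ for $h\in N'(u)$, and $P(u,h)=0$ otherwise. Let $P_I$ consist of the rows of $P$ indexed by $I$. For every fixed $z\in\{0,1\}^B$,
\[
\Ex\,\|Pz-\Phi P_Iz\|_2^2=O(|U|/m).
\]
\end{enumerate}
The pieces and the sublists are deterministic.
\end{lemma}

\begin{proof}
If $|U|\le R$, take no pieces, $N'=N$, $I=U$, and let $\Phi$ be the identity. Otherwise put
\[
\nu=\left\lfloor\frac{\gamma\log n}{\log m}\right\rfloor,\qquad
\delta=\frac1{4\lceil n^{1/\nu}\rceil},\qquad
\xi=\frac1{\lceil|U|n^{2\gamma}/R\rceil}.
\]
Then $1\le\nu=O(1)$, $m^\nu\le n^\gamma$, $1/\delta\le4m^{2/\gamma}$, and $(4\delta)^\nu\le1/n\le\xi$.

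Form a bipartite graph by joining $u$ to each $h\in N(u)$ with an edge of weight $w(uh)=2^{-\lceil\log_2|N(u)|\rceil}$. Let $\mu(u)=1$ for $u\in U$. For $h\in B$, let $\mu(h)$ be the least integral power of two that is at least $|U|/|B|$ and at least the weighted degree of $h$. Then $\mu(B)\le4|U|$. Every vertex $a$ has weighted degree at most $\mu(a)$, and hence at most $2\Gamma\mu(a)$ edges.

We will delete edges but keep $\mu$ fixed. For the current edge set, define
\[
(Tf)(a)=\frac1{\mu(a)}\sum_{b}w(ab)f(b).
\]
This operator has nonnegative entries and is self-adjoint for $\langle f,f'\rangle_\mu=\sum_a\mu(a)f(a)f'(a)$. It does not increase the maximum norm, the $L^1(\mu)$ norm or the $L^2(\mu)$ norm $\|\cdot\|_\mu$.

\medskip\noindent\textbf{Part 1: Finding the pieces.}
Call a nonempty vertex set $X$ a \emph{core} if every $a\in X$ has current edges of total weight at least $\delta\mu(a)$ into $X$. Process each $u\in U$ as follows. Starting with the indicator function $f_0=\mathbf 1_u$, compute
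\[
f_{j+1}=\max\{Tf_j-\xi,\,0\}\qquad(0\le j<2\nu),
\]
and let $S$ be the union of the supports of $f_0,\dots,f_{2\nu}$. Each $Tf_j$ has $L^1(\mu)$ norm at most 1, so $\mu(S)\le(2\nu+1)/\xi$. Repeatedly remove from $S$ any vertex $a$ whose weight into the remaining set is less than $\delta\mu(a)$. If a core $X$ remains, make $X\cap B$ a piece, give it to all elements of $X\cap U$, delete the edges inside $X$, and process $u$ again. If nothing remains, move on to the next $u$. At the end, $N'(u)$ is the set of remaining neighbors of $u$.

Each core that contains $a$ deletes weight at least $\delta\mu(a)$ at $a$. So $a$ lies in at most $1/\delta$ cores. A piece has at most $\mu(S)|B|/|U|=O(|B|n^{2\gamma}/R)$ elements. This proves (a) and (b). Every core meets $U$, so there are at most $|U|(1+1/\delta)$ attempts. Each takes $\TL(\Gamma/\xi)$ time in exact arithmetic, which is within the stated bound.

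\medskip\noindent\textbf{Part 2: The remaining graph has few large eigenvalues.}
Consider the last attempt for $u$, in which all of $S$ is removed. Orient each edge inside $S$ away from the end that was removed first. Then the weight leaving $a$ is less than $\delta\mu(a)$, and the weight entering $b$ is at most $\mu(b)$. For nonnegative $f,f'$ supported on $S$, the Cauchy--Schwarz inequality gives
\[
\sum_{a\to b}w(ab)f(a)f'(b)\le\sqrt\delta\,\|f\|_\mu\|f'\|_\mu .
\]
Adding the same bound with $f$ and $f'$ exchanged, we get $\langle f',Tf\rangle_\mu\le2\sqrt\delta\,\|f\|_\mu\|f'\|_\mu$. Since $\|f_{j+1}\|_\mu^2\le\langle f_{j+1},Tf_j\rangle_\mu$, it follows that $\|f_{j+1}\|_\mu\le2\sqrt\delta\,\|f_j\|_\mu$. Thus $f_{2\nu}(u)\le(4\delta)^\nu\le\xi$. By induction, $T^j\mathbf 1_u\le f_j+j\xi$ pointwise. Hence
\[
(T^{2\nu}\mathbf 1_u)(u)\le(2\nu+1)\xi .
\]
Later deletions only decrease the left side.

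Let $W$ be the restriction of the final $T^2$ to $U$. Then $W=P\,\mathrm{diag}(\mu|_B)^{-1}P^{\top}$ is symmetric, with eigenvalues in $[0,1]$. Summing the last inequality over $u$ gives
\begin{equation}\label{eq:trace}
\Tr W^\nu\le(2\nu+1)|U|\xi=O(Rn^{-2\gamma}).
\end{equation}

\medskip\noindent\textbf{Part 3: Interpolation.}
Let $\psi(x)=1-(1-x)^m$ and $\Pi=\psi(W)^\nu$. On $[0,1]$ we have $0\le\psi(x)\le\min\{1,mx\}$. So by \eqref{eq:trace}, the Frobenius norm of $\Pi$ satisfies
\[
\|\Pi\|_F^2\le m^\nu\Tr W^\nu=O(Rn^{-\gamma})=O(R/m).
\]
Let $y=Pz\in[0,1]^U$, and write $y=Qz'$ with $Q=P\,\mathrm{diag}(\mu|_B)^{-1/2}$. Here $QQ^\top=W$ and $\|z'\|_2^2\le\mu(B)\le4|U|$. Therefore
\[
\|y-\Pi y\|_2^2\le4|U|\max_{0\le x\le1}x\big(1-\psi(x)^\nu\big)^2
\le4|U|\nu^2\max_{0\le x\le1}x(1-x)^{2m}=O(|U|/m).
\]
Let $I=(u_1,\dots,u_R)$ consist of independent uniform elements of $U$, and let the $j$-th column of $\Phi$ be $(|U|/R)\,\Pi\mathbf 1_{u_j}$. Then $\Phi P_Iz$ is the average of $R$ independent vectors $|U|\,y(u_j)\,\Pi\mathbf 1_{u_j}$, each with mean $\Pi y$. Its total variance is at most
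\[
\frac{|U|}R\sum_{u\in U}y(u)^2\|\Pi\mathbf 1_u\|_2^2\le\frac{|U|}R\|\Pi\|_F^2=O(|U|/m).
\]
This proves (c) for the exact matrix $\Phi$.

Each column of $\Phi$ takes $\nu m$ multiplications by $W$, and each multiplication takes $O(|U|\Gamma)$ time through the factorization of $W$. We round to $20\log_2 n$ fractional bits after every step. The matrices $W$, $\mathrm{Id}-W$ and $\psi(W)$ have norm at most 1, so the rounding errors only add up. They change $\Phi P_Iz$ by less than $1/n$ in Euclidean norm.
\end{proof}

\section{Searching nested lists}\label{sec:search}

\begin{definition}[Hierarchy]\label{def:hier}
Let $g\in\{2,3,4\}$. A \emph{$g$-hierarchy} consists of a set $H$ of hubs, sets $U_0,\dots,U_{g-1}$ of at most $n$ \emph{cells} each, and a parent--child relation between $U_{i-1}$ and $U_i$ for $1\le i\le g-1$. Each cell $u$ has a list $L(u)\subseteq H$. Outside $U_{g-1}$, this list is the union of the lists of the children of $u$. There are also numbers $M_0=1$ and $K_i,M_i$ for $1\le i\le g-1$, such that:
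\begin{enumerate}[label=(H\arabic*),noitemsep]
\item\label{h1} $K_i\ge n^{\Omega(1)}$, $K_i\ge M_{i-1}$, and $K_i^C\le M_i\le n^\theta$.
\item\label{h2} $|U_i|=\TL(n/M_i)$. A cell of $U_{i-1}$ has at most $K_i$ children, and a cell of $U_i$ has at most $K_iM_i$ parents.
\item\label{h3} $|H|\le n^{1-b_g-9\gamma}$, and every list has at most $\Gamma=n^{b_{g-1}/2+\gamma}$ hubs.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:search}
In a $g$-hierarchy, we can mark some cells as \emph{open} and some others as \emph{settled}, so that all cells of $U_0$ are open, and every child of an open cell is marked unless its list is empty. Given $Z\in\{0,1\}^{H\times V}$, we can then compute a bit $\out(u,t)$ for every open cell $u$ and every $t\in V$, such that:
\begin{enumerate}[label=(O\arabic*),noitemsep]
\item\label{o1} If $\out(u,t)=1$, then $Z(h,t)=1$ for some $h\in L(u)$.
\item\label{o2} If $u$ has a settled child $u'$ with $Z(h,t)=1$ for all $h\in L(u')$, then $\out(u,t)=1$.
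\item\label{o3} If $u\in U_{g-1}$ and $Z(h,t)=1$ for some $h\in L(u)$, then $\out(u,t)=1$.
\end{enumerate}
The marks do not depend on $Z$. The output is always correct, and the expected running time is $n^{2+o(1)}$.
\end{lemma}

The rest of this section proves the lemma. The algorithm has stages $i=0,\dots,g-1$, and stage $i$ computes the bits of the open cells of $U_i$. Put
\[
\Lambda_0=1,\qquad\Lambda_i=K_i^{9/\gamma}\ \ (i\ge1),\qquad\beta_i=n^{b_i-b_g-9\gamma+3\gamma i}.
\]
By \ref{h1}, $\Lambda_i^3\le M_i$. Stage $i$ starts with a family $\mathcal B_i$ of subsets of $H$, called \emph{blocks}, that satisfies the following invariant.

\begin{quote}
Each block has at most $\beta_i$ hubs, and each hub lies in at most $\Lambda_i$ blocks. Each open cell of $U_i$ \emph{owns} at most $\Lambda_i$ blocks, which together cover its list.
\end{quote}

For $i=0$, take $\mathcal B_0=\{H\}$. Merging two blocks of size at most $\beta_i/2$ preserves the invariant, and we do so while it is possible. Afterwards, $|\mathcal B_i|\le1+2\Lambda_i|H|/\beta_i\le1+2\Lambda_in^{1-b_i-3\gamma i}$. Since $\Lambda_i^2\le n^\theta$, in every stage
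\begin{equation}\label{eq:blocks}
\Lambda_i|\mathcal B_i|=O(n^{1-b_i}).
\end{equation}

In the last stage, a block has at most $\beta_{g-1}\le R_{g-1}$ hubs. For each block, we multiply the incidence matrix between its owners and its hubs by the corresponding rows of $Z$. This tells us exactly which lists contain a hub $h$ with $Z(h,t)=1$, which gives \ref{o1} and \ref{o3}. The products have at most $\Lambda_{g-1}|U_{g-1}|=\TL(n)$ rows in total. By \eqref{eq:blocks} and \Cref{lem:fmm}, they take $n^{2+o(1)}$ time.

Now fix a stage $i\le g-2$. Write $\Lambda=\Lambda_i$, $K=K_{i+1}$, $M=M_{i+1}$ and $m=K^4$. Note that $\Lambda^3\le K$.

\subsection{Part 1: Mark the children}

A cell $u\in U_{i+1}$ starts out \emph{active} if it has an open parent and a nonempty list. It keeps a residual list $L'(u)$, which is initially $L(u)$. We proceed in rounds until no cell is active.

In a round, a block $B\in\mathcal B_i$ is \emph{heavy} for an active cell $u$ if $|B\cap L'(u)|\ge|L'(u)|/\Lambda$. By the invariant, $u$ has at most $\Lambda^2$ heavy blocks, and \emph{every open parent of $u$ owns at least one of them}. For each block $B$, let $U_B$ be the set of active cells for which $B$ is heavy. If $U_B\ne\emptyset$, we call \Cref{lem:split} on $U_B$ and $B$, with the lists $N(u)=B\cap L'(u)$ and the parameters $R_i$ and $m$. We say that $u\in U_B$ is \emph{good} in this call if $|N'(u)|\ge|N(u)|/2$. At the end of the round, we treat each active cell $u$ as follows.

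\begin{itemize}[noitemsep]
\item If $u$ is good in the calls for all its heavy blocks, it becomes settled and inactive.
\item Otherwise, choose a call in which $u$ is not good. The cell becomes an owner of the pieces given to it in that call, and we delete $N(u)\setminus N'(u)$ from $L'(u)$. If $L'(u)$ is now empty, $u$ becomes open and inactive.
\end{itemize}

In the second case, $L'(u)$ loses at least a $1/(2\Lambda)$ fraction of its hubs. So there are $O(\Lambda\log n)$ rounds.

Let $\mathcal B_{i+1}$ consist of the pieces from all calls of this stage. Each piece has at most $\beta_in^{3\gamma}/R_i=\beta_{i+1}$ hubs. A hub lies in at most $O(\Lambda\log n)\cdot\Lambda\cdot4K^{8/\gamma}\le\Lambda_{i+1}$ pieces, and the same bound holds for the number of pieces that a cell owns. An open cell has an empty residual list, so its pieces cover its original list. Hence the invariant holds for stage $i+1$.

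\subsection{Part 2: Compute the output bits}

All bits start at 0. For each call of Part 1, with block $B$, we run the steps below. Here $P$, $I$ and $\Phi$ come from the call, and $Z$ is restricted to the rows in $B$.

\begin{enumerate}[noitemsep]
\item\label{s1} Compute $Y_0=P_IZ$ directly. Then compute $Y=\Phi Y_0$ by FMM.
\item\label{s2} For each good cell $u'$, draw $m$ independent uniform hubs from $N'(u')$. Let $X(u',t)$ be the fraction of these hubs with $Z(h,t)=1$, multiplied by the sum of row $u'$ of $P$.
\item\label{s3} For each good cell $u'$ and each $t$, let $F(u',t)=X(u',t)-Y(u',t)$ if this difference exceeds $1/(16K)$ in absolute value. All other entries of $F$ are 0.
\item\label{s4} Let $A$ be the 0/1 matrix whose rows are the open owners $u\in U_i$ of $B$, with $A(u,u')=1$ if $u'\in U_B$ is a good child of $u$. Compute $A\Phi$ directly and $(A\Phi)Y_0$ by FMM. Add $AF$ by passing each nonzero entry $F(u',t)$ to the parents of $u'$.
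\item\label{s5} Wherever the resulting matrix $A(Y+F)$ exceeds $1/8$, set $\out(u,t)=1$.
\end{enumerate}

On good rows, $Y+F$ differs from $X$ by at most $1/(16K)$ in every entry. A cell has at most $K$ children. So the value tested in Step \ref{s5} is within $1/16$ of the sum of the nonnegative numbers $X(u',t)$ over the good children $u'$ of $u$.

If the value exceeds $1/8$, then some $X(u',t)$ is positive. So $Z(h,t)=1$ for some $h\in N'(u')\subseteq L(u)$, which proves \ref{o1}. For \ref{o2}, consider the round in which $u'$ became settled. The parent $u$ owns a block that is heavy for $u'$ in this round, and $u'$ is good in the call for that block. Row $u'$ of $P$ therefore has sum greater than $1/4$. If $Z(h,t)=1$ for all $h\in L(u')$, then $X(u',t)>1/4$, and the tested value exceeds $1/4-1/16>1/8$.

\subsection{Part 3: The running time}

By \eqref{eq:blocks}, the stage makes $\TL(n^{1-b_i})$ calls. Summing over these calls,
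\begin{equation}\label{eq:rows}
\sum|U_B|=\TL(\Lambda^3n/M)=\TL(Kn/M),\qquad
\sum(\text{number of rows of }A)=\TL(\Lambda^2n/M_i)=\TL(n).
\end{equation}
Since $i\le g-2$, we have $\Gamma n^{3\gamma}\le n^{b_{g-1}}\le R_i\le\sqrt n$. So a call to \Cref{lem:split} takes $\TL(|U_B|\,n)$ time, and all calls together take $\TL(n^2)$ time. Maintaining the residual lists and the heavy blocks takes $\TL(n\Gamma\Lambda^2)$ time.

The matrices $Y_0$ cost $\TL(n^{1-b_i}\cdot R_i\Gamma n)=\TL(n^{2-b_{i+1}}\Gamma)=\TL(n^2)$ in total. The matrices $A\Phi$ cost $\TL(nKR_i)$. By \Cref{lem:fmm} and \eqref{eq:rows}, the products in Steps \ref{s1} and \ref{s4} cost $n^{2+o(1)}$. Steps \ref{s2} and \ref{s3} cost $\TL(K^5n^2/M)=\TL(n^2)$.

It remains to bound the cost of adding $AF$. Fix a call and a column $t$. For a good cell $u'$, the number $X(u',t)$ has mean $(PZ)(u',t)$ and variance at most $1/m$. Together with \Cref{lem:split}(c), this gives
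\[
\Ex\sum_{u'\text{ good}}\big(X(u',t)-Y(u',t)\big)^2=O(|U_B|/m).
\]
So the expected number of nonzero entries in column $t$ of $F$ is $O(K^2|U_B|/m)=O(|U_B|/K^2)$. Each is passed to at most $KM$ parents. By \eqref{eq:rows}, the expected cost over all calls is $\TL(n)$ per column, and $\TL(n^2)$ in total. This completes the proof of \Cref{lem:search}.

When we use the lemma, we stop a run after twice its expected time bound and try again, up to $O(\log n)$ times. Some run finishes with high probability.

\section{Using a hub near an endpoint}\label{sec:hub}

\begin{lemma}\label{lem:hub}
Let $g\in\{2,3,4\}$. Let $\tau,r\ge0$ be integers such that $g$ divides $\tau$ and $\tau+r\le d$. Let $H\subseteq A_{\js}$ have at most $n^{1-b_g-9\gamma}$ vertices, and let each $s\in V$ have a set $S(s)\subseteq H$ of at most $n^{b_{g-1}/2}$ vertices. There is an $n^{2+o(1)}$-time procedure \hub\ with the following property. If it is run between two calls to \desc, then with high probability, at the end,
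\[
\est(s,t)\le d+2r+2\tau\,\frac{g-1}g+O(d^{3/4}\log d)
\]
for every shortest path $z_0=s,\dots,z_d=t$ such that $|z_\tau h|\le r$ for some $h\in S(s)$.
\end{lemma}

Fix such a path and such a hub $h$. Let
\[
\sigma=\lceil d^{3/4}\rceil,\qquad
\kappa=\lceil\log_2(C(d+1))\rceil+1,\qquad
N_0=3\kappa\,(\lceil d/\sigma\rceil+1)=O(d^{1/4}\log d).
\]
Let $\ell(x)$ be the largest level among $z_0,\dots,z_{\min\{x,d\}}$. Some vertex among $z_0,\dots,z_x$ has level $\ell(x)$, so
\begin{equation}\label{eq:pivot}
|s\,\piv_j(s)|\le x+\rho\qquad\text{for all }j\le\ell(x).
\end{equation}
Call a position $x$ a \emph{jump} if $\ell(x+\sigma)\ge\ell(x)+3\kappa$. By moving in steps of length $\sigma$, we see that for $x\le y\le d$,
\begin{equation}\label{eq:nojump}
\ell(y)+3\kappa\le\ell(x)+N_0\qquad\text{if there is no jump in }[x,y).
\end{equation}
For $1\le i\le g-1$, let $x_i$ be the first jump in $[i\tau/g,\tau]$, if there is one. We call the path \emph{regular} if $x_{g-1}$ exists and $\ell(x_{g-1})+3\kappa\le\js$.

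\subsection{Paths that are not regular}

For these paths the two calls to \desc\ suffice. Let $\bar x=(g-1)\tau/g$ and $j=\min\{\ell(\tau),\js\}$. If $x_{g-1}$ does not exist, apply \eqref{eq:nojump} to $[\bar x,\tau)$. Otherwise $\js<\ell(x_{g-1})+3\kappa$, and we apply it to $[\bar x,x_{g-1})$. In both cases $j\le\ell(\bar x)+N_0$.

Let $x\le\tau$ be the first position whose vertex has level at least $\js$, and let $x=\tau$ if there is none. Put $u=\piv_{\js}(z_x)$. Since $h\in A_{\js}$, we have $|z_xu|\le\max\{r,\rho\}$. All vertices before $z_x$ have level at most $j$. Let $z_{x'}$ be the last vertex after $z_x$ of level greater than $j$, and put $v=\piv_j(z_{x'})$. If there is none, put $x'=x$ and $v=u$.

By \Cref{lem:top}, this is a $j$-bridge of excess $2r+O(\sqrt d)$ after the first call to \desc. Apply \Cref{lem:descend} to the second call, with $i=\min\{\ell(\bar x),j\}$. By \eqref{eq:pivot}, the error is at most $2r+2\bar x+O(N_0\sqrt d)$, as required.

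\subsection{Regular paths: the procedure}

For a regular path, $x_1\le\dots\le x_{g-1}$ all exist. Put $x_0=0$, $x_g=\tau$ and $\ell_i=\ell(x_i)$. The procedure does not know these numbers. It tries all nondecreasing sequences $(x_i)$ and $(\ell_i)$ with $x_{g-1}\le\tau$ and $\ell_{g-1}+3\kappa\le\js$, and there are constantly many of them. For each choice it builds a $g$-hierarchy. For $1\le i\le g-1$, set
\[
j_i=\ell_i+i\kappa\le\js,\qquad M_i=D_{j_i},\qquad K_i=(D_{j_i-\kappa+1})^{d+1}.
\]
We have $2^{\kappa-1}\ge C(d+1)$, and $j_{i-1}\le j_i-\kappa$ for $i\ge2$. So \ref{h1} holds.

\medskip\noindent\textbf{Cells.}
The cells of $U_0$ are the single vertices, and each is its own \emph{center}. For $i\ge1$, take the vertices $v$ with $|v\,\piv_{j_i}(v)|\le2\sigma$ and group them by this pivot. Split each group into as few cells of size at most $M_i$ as possible. The center $\ctr(u)$ of such a cell $u$ is the common pivot. Then $|U_i|=\TL(n/M_i)$.

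\medskip\noindent\textbf{Parents.}
A cell $u\in U_{i-1}$ is a parent of $u'\in U_i$ if some walk of length at most $x_i-x_{i-1}$ joins a vertex of $u$ to a vertex of $u'$ and uses only vertices of level at most $\ell_i$. By \Cref{lem:sample}, such walks reach at most $(D_{\ell_i+1})^d$ vertices from any given vertex. So $u$ has at most $M_{i-1}(D_{\ell_i+1})^d\le K_i$ children, and $u'$ has at most $M_iK_i$ parents. This proves \ref{h2}.

\medskip\noindent\textbf{Lists.}
Let $\est_0$ be the table after the first call to \desc, and put
\[
\lambda_i=\tau-x_i+r+4(g-i)\sigma .
\]
For $u\in U_{g-1}$, let $L(u)$ consist of the hubs $h'$ that satisfy $\est_0(h',\ctr(u))\le\lambda_{g-1}$ and lie in $S(s')$ for some ancestor $s'\in U_0$ of $u$. The other lists are the unions required by \Cref{def:hier}. A cell has at most $n^{6\theta}$ ancestors in $U_0$ and at most $n^{3\theta}$ descendants in $U_{g-1}$. So \ref{h3} holds, and the hierarchy can be built in $O(n^2)$ time. The centers of a cell of $U_i$ and of any of its children are at distance at most $x_{i+1}-x_i+4\sigma=\lambda_i-\lambda_{i+1}$. Therefore
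\begin{equation}\label{eq:radius}
|\ctr(u)\,h'|\le\lambda_i\qquad\text{for all }u\in U_i\text{ and }h'\in L(u).
\end{equation}

\medskip\noindent\textbf{Updates.}
For each integer $a$ with $0\le a\le4d$, apply \Cref{lem:search} to the matrix with $Z(h',v)=1$ exactly when $\est_0(h',v)\le a$. Whenever $\out(u,v)=1$ for a cell $u\in U_i$, set
\[
\est(\ctr(u),v)\gets\min\{\est(\ctr(u),v),\ \lambda_i+a\}.
\]
By \ref{o1} and \eqref{eq:radius}, this never underestimates a distance, even for a wrong choice of the parameters. The total time is $n^{2+o(1)}$.

\subsection{Regular paths: the error}

Consider the right choice of the parameters. For $1\le i\le g-1$, the position $x_i$ is a jump, so a vertex of level at least $j_i$ lies within $\sigma$ of $z_{x_i}$. Hence $z_{x_i}$ is within $\sigma+\rho\le2\sigma$ of $A_{j_i}$, and it belongs to a cell $u_i\in U_i$. Let $u_0=\{s\}$. The path itself shows that $u_{i-1}$ is a parent of $u_i$. By \Cref{lem:top},
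\[
\est_0(h,\ctr(u_{g-1}))\le r+\tau-x_{g-1}+2\sigma+O(\sqrt d)\le\lambda_{g-1}.
\]
So $h$ lies on the lists of all of $u_0,\dots,u_{g-1}$.

Let $i$ be the largest index such that $u_0,\dots,u_i$ are all open, and put $\Delta=2(\tau-x_{i+1})+2r$. We claim that after the updates, every vertex $v$ within distance $\rho$ of the path satisfies
\begin{equation}\label{eq:claim}
\est(\ctr(u_i),v)\le(\tau-x_i)+|z_\tau v|+\Delta+O(\sigma).
\end{equation}
There are two cases. In both, \Cref{lem:top} applies and the threshold that we use is at most $4d$, because $d\ge d_0$.

\begin{enumerate}
\item $i=g-1$.

We have $\est_0(h,v)\le r+|z_\tau v|+O(\sqrt d)$. By \ref{o3}, the procedure sets $\out(u_i,v)=1$ for the threshold $a=\est_0(h,v)$. Adding $\lambda_{g-1}$ gives \eqref{eq:claim}, since here $\Delta=2r$.

\item $i\le g-2$.

The cell $u_{i+1}$ is settled. By \eqref{eq:radius}, \emph{every} $h'\in L(u_{i+1})$ satisfies
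\begin{align*}
\est_0(h',v)&\le\lambda_{i+1}+|\ctr(u_{i+1})\,v|+O(\sqrt d)\\
&\le2(\tau-x_{i+1})+r+|z_\tau v|+O(\sigma).
\end{align*}
By \ref{o2}, the procedure sets $\out(u_i,v)=1$ when $a$ is the largest of these estimates. Adding $\lambda_i$ gives \eqref{eq:claim}.
\end{enumerate}

Since $x_{i+1}\ge(i+1)\tau/g$, we have
\begin{equation}\label{eq:balance}
\Delta+\frac{2i\tau}g\le2r+2\tau\,\frac{g-1}g .
\end{equation}
If $i=0$, then \eqref{eq:claim} with $v=t$ proves the lemma.

For $i\ge1$, we exhibit a $j_i$-bridge of excess $\Delta+O(\sigma)$. Its left end is $z_{x_i}$, with the pivot $\ctr(u_i)$. All earlier vertices have level at most $\ell_i<j_i$. If some vertex at a position $x'\ge\tau$ has level at least $j_i$, take the last one and let $v=\piv_{j_i}(z_{x'})$. Then \eqref{eq:claim} bounds the excess. Otherwise take $x'=\tau$ and $v=\piv_{\js}(z_\tau)\in A_{j_i}$. Then $|z_\tau v|\le r$, and by \Cref{lem:top} the excess is at most $2r+O(\sigma)\le\Delta+O(\sigma)$.

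By \eqref{eq:nojump}, we have $0\le j_i-\ell(i\tau/g)\le N_0$. Apply \Cref{lem:descend} to the second call to \desc, going from level $j_i$ down to level $\ell(i\tau/g)$. With \eqref{eq:pivot}, we get
\[
\est(s,t)\le d+\Delta+\frac{2i\tau}g+O(\sigma+N_0\sqrt d).
\]
Together with \eqref{eq:balance}, this completes the proof of \Cref{lem:hub}.

\section{Our Main Algorithm}\label{sec:main}

We now cover each end of the path by six windows. In each window, either we find a hub and apply \Cref{lem:hub}, or the path has few ways to continue. The hubs come from the following lemma, which we prove in \Cref{app:cover}.

\begin{lemma}\label{lem:cover}
Given $r\ge0$ and $0<p\le1/2$, we can compute in $O(n^2)$ time a set $H$ of $\TL(n^{1-p})$ vertices such that the following holds with high probability. Call a vertex \emph{uncovered} if it is farther than $r$ from $H$. Then $|B(w,r)|\le n^p$ for every uncovered $w$, and $B(y,r)$ contains at most $n^p$ uncovered vertices for every $y\in V$. The balls $B(w,r)$ of the uncovered vertices are listed within the same time.
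\end{lemma}

Let $e$ be the least multiple of 216 with $485e/108\ge d$. We aim at an error of about $2e$. Define $a_0=0$, $a_1=e$, and $a_q=e+a_{q-1}/g_q$ for $2\le q\le6$, with $g_q$ as in \Cref{tab:windows}. All these numbers are integers. Let $r_q=a_q-a_{q-1}$. Since $2a_6+e=485e/108$ and $d\ge d_0$,
\[
0\le d-2a_6\le e .
\]

\begin{table}[h]
\centering
\begin{tabular}{c|cccccc}
\toprule
$q$ & 1 & 2 & 3 & 4 & 5 & 6\\
\midrule
$g_q$ & -- & 4 & 3 & 3 & 3 & 2\\
$a_q/e$ & $1$ & $5/4$ & $17/12$ & $53/36$ & $161/108$ & $377/216$\\
$p_q$ & 0.001 & 0.001 & 0.025 & 0.025 & 0.025 & 0.17\\
$p_1+\dots+p_q$ & 0.001 & 0.002 & 0.027 & 0.052 & 0.077 & 0.247\\
\bottomrule
\end{tabular}
\caption{The six windows. For $q\ge2$ and $g=g_q$, we have $p_q>b_g+9\gamma$ and $p_1+\dots+p_{q-1}\le b_{g-1}/2$.}
\label{tab:windows}
\end{table}

Let $H_q$ be the set given by \Cref{lem:cover} for $r_q$ and $p_q$. The union of these six sets is the set of hubs that we add to $A_0,\dots,A_{\js}$. A vertex is \emph{$q$-covered} if it is within $r_q$ of $H_q$. For each $s\in V$, let $W_0(s)=\{s\}$ and
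\[
W_q(s)=\bigcup\big\{B(w,r_q):\ w\in W_{q-1}(s)\text{ is not $q$-covered}\big\}.
\]
Every vertex of $W_q(s)$ is within $a_q$ of $s$. By induction on $q$, the two bounds of \Cref{lem:cover} give
\begin{equation}\label{eq:W}
|W_q(s)|\le n^{p_1+\dots+p_q}\qquad\text{and}\qquad|\{s:y\in W_q(s)\}|\le n^{p_1+\dots+p_q}\quad\text{for all }y\in V .
\end{equation}
Let $S_q(s)$ contain a nearest vertex of $H_q$ for each $q$-covered $w\in W_{q-1}(s)$. All the sets $W_q(s)$ and $S_q(s)$ can be listed in $O(n^2)$ time.

\begin{algorithm}[H]
\caption{The algorithm for distance $d$}
\label{alg:main}
Compute the sets $H_q$, $W_q(\cdot)$, $S_q(\cdot)$ and $A_j$, and the graphs $G_j$\;
\desc\;
\For{$q=2$ \KwTo $6$}{
  \hub\ with $g=g_q$, $\tau=a_{q-1}$, $r=r_q$, $H=H_q$ and $S=S_q$\;
}
For all $s,t$, lower $\est(s,t)$ to $\min_{h\in A_J}\big(\est(s,h)+\est(h,t)\big)$, using only estimates at most $3d$\nllabel{line:center}\;
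\ForEach{$s\in V$ and $w\in W_6(s)$ with $|w\,\piv_J(w)|>e$}{
  \ForEach{$w'\in B(w,d-2a_6)$ and $t$ with $w'\in W_6(t)$}{
    $\est(s,t)\gets\min\{\est(s,t),d\}$\nllabel{line:enum}\;
  }
}
\desc\;
\end{algorithm}

\subsection{The running time}

By \Cref{tab:windows} and \eqref{eq:W}, the five calls to \hub\ satisfy the hypotheses of \Cref{lem:hub}. Line~\ref{line:center} reduces to $O(d^2)$ Boolean products of shape $n\times\TL(\sqrt n)\times n$, so it takes $n^{2+o(1)}$ time by \Cref{lem:fmm}.

In the enumeration, $B(w,d-2a_6)\subseteq\ball_J(w)$ has fewer than $\sqrt n$ vertices. We list it once for each $w$, in $O(n)$ time. By \eqref{eq:W}, Line~\ref{line:enum} is executed at most
\[
n\cdot n^{0.247}\cdot n^{1/2}\cdot n^{0.247}=n^{1.994}
\]
times. Each execution is justified by a walk from $s$ to $t$ of length at most $d$.

Thus \Cref{alg:main} takes $\TL(n^{2+1/(2k)})$ time. We run it for at most $5k$ values of $d$. Including the initialization, the total time is $O(n^{2+1/k})$.

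\subsection{Proof of \Cref{thm:main}}

Let $z_0=s,\dots,z_d=t$ be a shortest path. We show that $\est(s,t)\le d+2e+O(d^{3/4}\log d)$. There are three cases.

\begin{enumerate}
\item For some $q$, the vertex $z_{a_{q-1}}$ or the vertex $z_{d-a_{q-1}}$ is $q$-covered.

By symmetry, assume the former, and take the smallest such $q$. Then $z_{a_{q-1}}\in W_{q-1}(s)$. If $q=1$, then $|s\,\piv_{\js}(s)|\le e$. By \Cref{lem:top}, the final loop of \desc\ gives an error of at most $2e+O(\sqrt d)$. If $q\ge2$, then $S_q(s)$ contains a hub within $r_q$ of $z_{a_{q-1}}$. By \Cref{lem:hub}, the error is at most $O(d^{3/4}\log d)$ plus
\[
2r_q+2a_{q-1}\frac{g_q-1}{g_q}=2\left(a_q-\frac{a_{q-1}}{g_q}\right)=2e .
\]

\item The vertex $z_{a_6}$ is within $e$ of $A_J$.

Since $A_J\subseteq A_{\js}$, \Cref{lem:top} shows that Line~\ref{line:center} gives an error of at most $2e+O(\sqrt d)$.

\item Neither of the above holds.

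Then $w=z_{a_6}$ lies in $W_6(s)$, the vertex $w'=z_{d-a_6}$ lies in $W_6(t)$, and $|w\,\piv_J(w)|>e$. So Line~\ref{line:enum} sets $\est(s,t)=d$.
\end{enumerate}

Finally, $2e\le216d/485+432$. Hence for $d_0\le d\le5k$,
\[
\est(s,t)\le\frac{701}{485}\,d+O(d^{3/4}\log d),
\]
where the hidden constant is absolute. Since $701/485<1.4454$, the right side is at most $1.446\,d$ once $d$ exceeds an absolute constant $c\ge d_0$. Pairs at distance more than $5k$ already have stretch at most $1.4$ after the initialization. This proves \Cref{thm:main}.\qed

\begin{remark}
The loss in our method is the term $2\tau(g-1)/g$ of \Cref{lem:hub}. Only one of the $g$ segments between $s$ and $z_\tau$ is crossed without error. Whether stretch $1+\varepsilon$ is possible in almost quadratic time, with a threshold that depends only on $\varepsilon$, remains open.
\end{remark}

\appendix

\section{Proof of \Cref{lem:sample}}\label{app:sample}

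A Chernoff bound controls the sizes of the random samples. The added hubs number $\TL(n^{0.999})=O(n/D_{\js})$. Fix $v$ and $j\ge1$, and order the vertices by their distance from $v$. The sample misses the first $D_j$ of them with probability at most $n^{-5}$, if the constant in the sampling rate is large enough. A union bound over $v$ and $j$ shows that every set $B(v,r)$ with at least $D_j$ vertices meets $A_j$. Adding hubs preserves this property.

It follows that $|\ball_j(v)|<D_j$ for all $v$. If $|v\,\piv_j(v)|>1$, then the closed neighborhood of $v$ lies in this ball. So for $1\le j<J$, the graph $G_j$ has $O(n+nD_j+|A_j|D_{j+1})=\TL(nD_j)$ edges, and $G_0$ has $O(nD_1)$ edges.

One breadth-first search from $A_j$ finds all the $j$-th pivots. A ball with $N$ vertices and known radius can be listed, with distances, in $O(N^2)$ time, because the search only scans edges inside the ball. Each $\ball_{j+1}(u)$ has fewer than $\sqrt n$ vertices, so all of them take $O(n^2)$ time.

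\section{Proof of \Cref{lem:cover}}\label{app:cover}

Start with a sample $H$ that contains each vertex independently with probability $\Theta(\log n)/n^p$, and mark the vertices within distance $r$ of it. As in \Cref{app:sample}, with high probability $|H|=\TL(n^{1-p})$ and $|B(w,r)|\le n^p$ for every unmarked $w$. List these balls in $O(n^{1+2p})$ time.

Now scan the vertices $y\in V$. If $y$ lies in the balls of more than $n^p$ currently unmarked vertices, add $y$ to $H$ and mark those vertices. Each addition marks more than $n^p$ new vertices, so there are at most $n^{1-p}$ additions. At the end, every $B(y,r)$ contains at most $n^p$ unmarked vertices. Every uncovered vertex is unmarked, so both bounds follow.

\end{document}
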